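\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}{Proposition}[section]
\newcommand{\R}{{\mathbb R}}
\newcommand{\LL}{{\mathbb L}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\Imm}{\operatorname{Im}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}

\begin{document}

\title[Superfluid vortex rings]{Uniqueness and Nondegeneracy of Superfluid Vortex Rings}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the traveling waves of the three-dimensional Gross-Pitaevskii equation,
\[ \Delta u+ic\,\partial_z u+u(1-|u|^2)=0 \ \mbox{ in } \R^3, \]
which minimize the energy at a prescribed momentum $p$. We first show that for large $p$ the minimizer is unique up to translations and a constant phase. It is a single vortex ring, and no other axisymmetric wave with the same momentum has an energy within a fixed fraction of the minimum.

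We then show that this ring has Morse index one and is nondegenerate, also under perturbations without symmetry. It follows that the large rings computed by Jones and Roberts form a $C^1$ curve with strictly decreasing speed, that each ring is orbitally stable, and that the wave of least action is unique at every small speed.
\end{abstract}

\maketitle

\section{Introduction}

This paper is concerned with the quantized vortex rings of a superfluid. They are traveling waves $\Psi=u(x_1,x_2,z-ct)$ of the Gross-Pitaevskii equation $i\Psi_t=\Delta\Psi+\Psi(1-|\Psi|^2)$, so that
\begin{equation}\label{TW}
\Delta u+ic\,\partial_z u+u(1-|u|^2)=0 \quad\mbox{in } \R^3 .
\end{equation}
By a \emph{traveling wave} we mean a nonconstant solution with $0<c<\sqrt2$ and finite energy
\[ E(u)=\int_{\R^3}e(u),\qquad e(u)=\frac12|\nabla u|^2+\frac14(1-|u|^2)^2 .\]
Such a solution tends to a constant $u_\infty$ of modulus one, and its momentum is
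\[ P(u)=\frac12\int_{\R^3}\la i\partial_zu,u-u_\infty\ra,\qquad \la a,b\ra=\operatorname{Re}(a\bar b).\]
We call $u$ \emph{axisymmetric} if it depends only on $z$ and $r=(x_1^2+x_2^2)^{1/2}$.

Jones, Putterman and Roberts \cite{JR,JPR} found numerically a curve of axisymmetric traveling waves. Its slow end consists of large vortex rings, which they expected to be stable. The existence theory is by now well developed. Slow rings were constructed by Bethuel-Orlandi-Smets \cite{BOS} and Chiron \cite{Ch}. Mari\c s \cite{Ma} obtained a wave of least action at each subsonic speed; see also \cite{BR}, and \cite{GLQW} for the recent solution of the planar existence problem. Waves with several rings are constructed in \cite{AHLW}. The minimization problem
\begin{equation}\label{Emin}
E_{\min}(p)=\inf\{E(u):\ P(u)=p\},
\end{equation}
with $P$ extended to the energy space as in \cite{CM}, was solved by Bethuel-Gravejat-Saut \cite{BGS} and Chiron-Mari\c s \cite{CM}. We shall use the following part of their results (\cite[Theorem 1.1 and Section 4]{CM}).

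\begin{theorem}\label{t0}
The function $E_{\min}$ is concave, and for large $p$ the infimum \eqref{Emin} is attained. Every minimizer is a traveling wave whose speed lies between the one-sided derivatives of $E_{\min}$ at $p$, and it is axisymmetric after a translation. The set of minimizers is orbitally stable for the semi-distance
$d_0(u,w)=\|\nabla u-\nabla w\|_{L^2}+\||u|-|w|\|_{L^2}$.
\end{theorem}

These results do not say that the minimizer is unique or nondegenerate. Thus it was not known whether the rings form a curve, whether their speeds fill an interval (a point raised in the introduction of \cite{Ma}), or whether an individual ring is stable. For the vortex pair in $\R^2$ the corresponding questions were settled by Chiron and Pacherie \cite{CP1,CP2,CP3}; nondegeneracy of the pair is also treated by Lin and Wei \cite{LW}. These are the closest earlier works. To our knowledge the three-dimensional problem has remained open. We solve it for large rings. Throughout we write
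\[ p=\pi^2R^2 .\]

\begin{theorem}\label{t1}
There exist $\delta>0$ and $p_0$ such that the following holds for $p\geq p_0$.

\noindent (i) Any two axisymmetric traveling waves with momentum $p$ and
\begin{equation}\label{class}
E(u)\le(1+\delta)\,2\pi^2R\log R
\end{equation}
have the same speed and coincide up to a translation in $z$ and a constant phase.

\noindent (ii) Problem \eqref{Emin} has exactly one minimizer $u_p$, up to translations and a constant phase. It satisfies \eqref{class}.

\noindent (iii) The zero set of $u_p$ is one circle, of radius $R+o(1)$. With $c(p)$ the speed of $u_p$,
\[ E_{\min}(p)=2\pi^2R(\log R+O(1)),\qquad c(p)=\frac{\log R+O(1)}{R}\qquad\mbox{as }p\to\infty.\]
\end{theorem}

Some bound on the energy is needed in (i), because the rarefaction pulses of \cite{CM2} also have large momentum. We normalize $u_p$ so that it is axisymmetric, vanishes in the plane $z=0$, and tends to $1$ at infinity.

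Our second result concerns the linearized operator at $u=u_p$,
\[ \LL\phi=-\Delta\phi-ic\,\partial_z\phi-(1-|u|^2)\phi+2\la u,\phi\ra u .\]
The form $Q(\phi)=\int\la\LL\phi,\phi\ra$ extends continuously from $C_c^\infty$ to the space
\[ X=\{\phi:\ \operatorname{Re}\phi\in H^1(\R^3),\ \Imm\phi\in L^6(\R^3),\ \nabla\Imm\phi\in L^2(\R^3)\}.\]
The gauge mode $iu$ does not belong to $X$.

\begin{theorem}\label{t2}
For $p\ge p_0$ the form $Q$ has Morse index one on $X$, and the kernel of $\LL$ in $X$ is spanned over $\R$ by $\partial_{x_1}u_p$, $\partial_{x_2}u_p$ and $\partial_zu_p$.
\end{theorem}

These two theorems determine the slow end of the Jones-Roberts curve.

\begin{theorem}\label{t3}
(i) The map $p\mapsto(u_p,c(p))$ is $C^1$ from $(p_0,\infty)$ to $C^k_{loc}(\R^3)\times\R$ for every $k$, and $E_{\min}'=c$, $c'<0$.

\noindent (ii) For each $c\in(0,c(p_0))$, the ring of speed $c$ is the only minimizer of the action $E-cP$ among all traveling waves of speed $c$, up to translations and a constant phase. In particular it is the solution of \cite{Ma}.

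\noindent (iii) Each $u_p$ is orbitally stable: for every $\epsilon>0$, a solution $\Psi$ with $d_0(\Psi(0),u_p)$ small enough satisfies $\inf_{y,\gamma}d_0(\Psi(t),e^{i\gamma}u_p(\cdot-y))<\epsilon$ for all $t$.
\end{theorem}

The method comes from the work of Lin and Wei \cite{LW} on a superfluid passing an obstacle. They write a solution as the product of a known one and a correction, and they use that the Madelung system for the correction is coercive where the flow is subsonic. For the planar vortex pair they blow up at the core, and they treat the one remaining mode by differentiating in the position of the vortex. Here the known solution is a ring, whose flow is subsonic outside a thin tube. Coercivity reduces uniqueness and nondegeneracy to the kernel of the planar vortex, and only the mode which changes the radius is left. For uniqueness we remove this mode using the momentum. For nondegeneracy we use $\partial_ru$, on which $Q$ can be computed exactly. No approximate solution is needed. The blow-up of a normalized difference is a standard device in local uniqueness problems; it was applied to vortex rings of the Euler equation in \cite{CQYZZ}.

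We use the following notation. Axisymmetric functions are regarded as functions on the half-plane $H=\{(r,z):r>0\}$, and $B(x,t)$ is a disc in $H$. We put
\[ dm=\frac{dx}{2\pi R}=\frac rR\,dr\,dz,\qquad \|f\|_A=\|f\|_{L^2(A,dm)} .\]
Constants in $C$, $O(\cdot)$ and $\lesssim$ are independent of $p$, except in statements on decay as $|x|\to\infty$. The symbol $o(1)$ refers to $p\to\infty$ and is uniform over the solutions considered. We pass to subsequences without mention.

\section{Basic properties and a priori estimates}

\subsection{Traveling waves and their momentum}
Let $u$ be a traveling wave and $\rho=|u|$. Then $u$ is real analytic, $\rho^2\le1+c^2/4$, and all derivatives of $u$ are bounded by universal constants \cite{Fa,BGS}. By \cite{Gr2} and elliptic estimates for $\nabla u$,
\begin{equation}\label{decay}
u-u_\infty=O(|x|^{-2}),\qquad |1-\rho^2|+|\nabla u|+|\nabla^2u|=O(|x|^{-3}).
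\end{equation}
With $V=\frac14\int(1-\rho^2)^2$, the Pohozaev identities \cite{Gr1} read
\begin{equation}\label{poho}
cP=\frac12\int|\partial_zu|^2+V=\frac12E+V .
\end{equation}
In particular $0<cP\le E$.

Let $j=\Imm(\bar u\nabla u)$. Fix a smooth function $g$ on $[0,\infty)$ with $g(s)=1/s$ for $s\ge1/4$, and put $k=g(\rho^2)j$. Where $\rho\ge1/2$, the field $k$ is the gradient of the locally defined phase $\theta$. For axisymmetric $u$ let $\omega=\partial_rk_z-\partial_zk_r$. Then $\omega$ is supported in $\{\rho\le1/2\}$, and
\[ |\omega|\lesssim|\nabla u|^2,\qquad |k-j|\lesssim|1-\rho^2||\nabla u|.\]
If $\rho\ge1/2$ on the boundary of a disc $B\subset H$, then $\int_B\omega\,dr\,dz=2\pi\deg(u,\partial B)$. We claim that
\begin{equation}\label{mom}
P(u)=\frac\pi2\int_Hr^2\omega\,dr\,dz+\pi R\int(k-j)_z\,dm .
\end{equation}
Indeed, take $u_\infty=1$ and $F=k-\nabla\Imm u$. Then $\la i\partial_zu,u-1\ra=(k-j)_z-F_z$. By \eqref{decay}, $F=\Imm((u^{-1}-1)\nabla u)=O(|x|^{-5})$ at infinity. Integration by parts gives $\int_{\R^3}F_z=-\pi\int_Hr^2\omega$, which proves \eqref{mom}. The last term in \eqref{mom} is $O(E)$.

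Fix a smooth axisymmetric $S^1$-valued map $w$ on the complement of the circle $\{r=1,z=0\}$. We choose it equal to $(r-1+iz)/|r-1+iz|$ near this circle and to $1$ outside a ball. The map $\min\{1,|r-S+iz|\}\,w(x/S)$ has energy $2\pi^2S\log S+O(S)$. By \eqref{mom}, which also holds for this map, its momentum is $\pi^2S^2+O(S)$. Choosing $S=R+O(1)$ suitably, we get
\begin{equation}\label{upper}
E_{\min}(p)\le2\pi^2R\log R+CR .
\end{equation}

We shall also use two standard tools.

\medskip\noindent
{\bf Growth of discs} (\cite{Je,Sa}, \cite[Chapter 4]{SS}). Let $\mathcal B_0$ be a finite family of disjoint closed discs, and let $\lambda\ge1$. There is a family $\mathcal B$ of disjoint closed discs which covers $\mathcal B_0$, whose sum of radii is $\lambda$ times that of $\mathcal B_0$, and which has the following property. For $B\in\mathcal B$ and any smooth $w:B\setminus\bigcup\mathcal B_0\to S^1$,
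\[ \frac12\int_{B\setminus\bigcup\mathcal B_0}|\nabla w|^2\ge\pi|\deg(w,\partial B)|\log\lambda .\]

\noindent
{\bf Clearing out} (\cite[Theorem 2]{BOS}, with $\epsilon=1/R$). Given $\tau>0$, there are $\kappa\in(0,1/20)$ and $\eta>0$ such that the following holds for large $R$. If $u$ is a traveling wave with $c\le4R^{-1}\log R$, and if its energy in the ball of $\R^3$ with center $x$ and radius $\kappa R$ is at most $\eta R\log R$, then $|u(x)|\ge1-\tau$.

\subsection{The Madelung system}
Where $u=\rho e^{i\theta}\neq0$, equation \eqref{TW} becomes
\begin{equation}\label{mad}
\frac{\Delta\rho}\rho=|\nabla\theta|^2+c\,\theta_z-(1-\rho^2),\qquad \dv(\rho^2v)=0,\qquad v=\nabla\theta+\frac c2\vec e_3 .
\end{equation}
Given two solutions, write $[f]=f_2-f_1$, $\hat f=(f_1+f_2)/2$ and $u_2=u_1e^{\sigma+i\psi}$. We have $\rho_1\Delta\rho_2-\rho_2\Delta\rho_1=\dv(\rho_1\rho_2\nabla\sigma)$. Subtracting the equations \eqref{mad} therefore gives a linear system
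\begin{equation}\label{sys}
\left\{\begin{array}{l}
\dv(\alpha\nabla\sigma)=\alpha\,(\beta\sigma+2b\cdot\nabla\psi+h),\\[1mm]
\dv(\alpha'\nabla\psi+\beta\sigma b+F)=0,
\end{array}\right.
\end{equation}
with
\begin{equation}\label{coef}
\alpha=\rho_1\rho_2,\quad \alpha'=\widehat{\rho^2},\quad \beta=\frac{[\rho^2]}{[\log\rho]},\quad b=\hat v,\quad h=[c]\,\hat\theta_z,\quad F=\frac{[c]}2(\alpha'-1)\vec e_3 .
\end{equation}
Here $\beta=2\rho_1^2$ where $\rho_1=\rho_2$. Differentiating \eqref{mad} shows that $(\sigma,\psi)=(\partial_l\log\rho,\partial_l\theta)$ also solves \eqref{sys}, for each Cartesian derivative $\partial_l$. In that case $\alpha=\alpha'=\rho^2$, $\beta=2\rho^2$, $b=v$ and $h=F=0$.

The next lemma is a localized form of the subsonic estimate in \cite[Section 2.3]{LW}.

\begin{lemma}\label{outer}
Let $d$ be the distance to a circle in $\R^3$, and let $t\geq1$. Assume that \eqref{sys} holds in $\{d\ge t\}$, with $\alpha,\alpha'\in[\frac9{10},\frac{11}{10}]$, $\beta\in[\frac32,\frac52]$ and $|b|\le\frac1{20}$. Assume also that $\psi$ is bounded and that $\sigma,\nabla\sigma,\nabla\psi,h,F$ are $O(|x|^{-3})$. Then
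\[ \int_{d\ge2t}(|\nabla\sigma|^2+\sigma^2+|\nabla\psi|^2)\lesssim\frac1{t^2}\int_{t\le d\le2t}(\sigma^2+\psi^2)+\int_{d\ge t}(h^2+|F|^2).\]
\end{lemma}

\begin{proof}
Let $\chi$ vanish for $d\le t$ and equal $1$ for $d\ge2t$, with $|\nabla\chi|\le2/t$. Test the two equations with $\chi^2\sigma$ and $\chi^2\psi$. There are no terms at infinity. The sum contains
\[ \int\chi^2\big(\alpha|\nabla\sigma|^2+\alpha\beta\sigma^2+\alpha'|\nabla\psi|^2+(2\alpha+\beta)\sigma\, b\cdot\nabla\psi\big),\]
which is coercive because $(2\alpha+\beta)|b|<1/4$. Every other term contains $\nabla\chi$, $h$ or $F$ and is handled by Young's inequality.
\end{proof}

We need the same change of variables in the quadratic form. Its density is
\[ q_0(\phi)=|\nabla\phi|^2-c\la i\partial_z\phi,\phi\ra-(1-\rho^2)|\phi|^2+2\la u,\phi\ra^2 .\]
Where $u\ne0$, put $\phi=u(\sigma+i\psi)$. Using $\frac12\Delta\rho^2=|\nabla u|^2+cj_z-\rho^2(1-\rho^2)$ and $\dv(\rho^2v)=0$, we find $q_0=q_1+\dv Y$, where
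\begin{align*}
q_1&=\rho^2(|\nabla\sigma|^2+|\nabla\psi|^2)+4\rho^2\sigma\,v\cdot\nabla\psi+2\rho^4\sigma^2,\\
Y&=\tfrac12(\sigma^2+\psi^2)\nabla\rho^2-2\rho^2\sigma\psi\,v .
\end{align*}
The density $q_1$ is positive definite in $(\sigma,\nabla\sigma,\nabla\psi)$ under the subsonic condition $2|v|^2<\rho^2$. Let $\chi$ be a cut-off which vanishes near the zeros of $u$ and equals $1$ outside a compact set. For compactly supported $\phi$ we then have $Q(\phi)=Q^\sharp(\phi)$, where
\begin{equation}\label{split}
Q^\sharp(\phi)=\int(1-\chi)q_0+\chi q_1-\nabla\chi\cdot Y .
\end{equation}

\subsection{The planar vortex}
Let $U(y)=f(|y|)\,(y_1+iy_2)/|y|$ be the degree one solution of
\begin{equation}\label{GL}
\Delta U+U(1-|U|^2)=0\quad\mbox{in }\R^2 .
\end{equation}
It vanishes only at $0$, $f'(0)>0$, and $1-f^2=O(|y|^{-2})$. If a solution $W$ of \eqref{GL} has $\int(1-|W|^2)^2<\infty$, this integral equals $2\pi n^2$, where $n$ is the degree of $W$ at infinity \cite{BMR}. Hence $W$ is a constant of modulus one if $n=0$. If $|n|=1$, then $W$ equals $U$ or $\bar U$ up to a translation and a constant phase \cite{Mi}.

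Let $\LL_U$, $Q_U$ and $Q_U^\sharp$ be defined as above, in $\R^2$ and with $c=0$. By \cite{DFK}, $Q_U\ge0$ on the space of $\phi$ with
\begin{equation}\label{dfk}
\int|\nabla\phi|^2+(1-f^2)|\phi|^2+\la U,\phi\ra^2<\infty,
\end{equation}
and equality holds only on the real span of $\partial_1U$ and $\partial_2U$. We need a slightly larger space. Let $\mathcal H$ consist of those $\phi\in H^1_{loc}(\R^2)$ which have the form $U(\sigma+i\psi)$ in $\{|y|\ge1\}$, with $\sigma,\nabla\sigma,\nabla\psi\in L^2$.

\begin{lemma}\label{planar}
If $\phi\in\mathcal H$ satisfies $\LL_U\phi=0$ or $Q^\sharp_U(\phi)\le0$, then $\phi$ is a real linear combination of $iU$, $\partial_1U$ and $\partial_2U$.
\end{lemma}

\begin{proof}
The form $Q_U^\sharp$ is continuous on $\mathcal H$. Compactly supported functions are dense in $\mathcal H$, as one sees by truncating $\psi$ and using a logarithmic cut-off. Hence $Q_U^\sharp\ge0$, and $Q^\sharp_U(\phi)\le0$ implies $\LL_U\phi=0$.

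Let then $\LL_U\phi=0$, and let $\psi_0(t)$ be the mean of $\psi$ on $\{|y|=t\}$. The phase gradient of $U$ is tangent to these circles, so the second equation in \eqref{sys} gives $(tf^2\psi_0')'=0$. Since $\nabla\psi\in L^2$, $\psi_0$ is constant. Poincar\'e's inequality on circles gives $(\psi-\psi_0)/|y|\in L^2(|y|\ge1)$. Therefore $\tilde\phi=\phi-i\psi_0U$ satisfies \eqref{dfk}. Testing its equation with cut-offs of $\tilde\phi$ gives $Q_U(\tilde\phi)=0$.
\end{proof}

\section{The profile of a wave of low energy}

Let $\mathcal S_p$ be the set of axisymmetric traveling waves with momentum $p$ which satisfy \eqref{class}, where $\delta\le1/20$ will be fixed below. For $u\in\mathcal S_p$ we have, by \eqref{poho},
\begin{equation}\label{basic}
\int e(u)\,dm\le(1+\delta)\pi\log R,\qquad c\le\frac{4\log R}R .
\end{equation}

\begin{proposition}\label{profile}
There are $\delta>0$ and $L_0\geq2$ such that, for large $p$, every $u\in\mathcal S_p$ has the following properties.

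\noindent (i) The function $u$ has exactly one zero $a$ in $\overline H$. After a translation in $z$ and a change of phase,
\begin{equation}\label{norm}
a=(R_u,0),\qquad \partial_ru(a)>0 .
\end{equation}
Moreover $R_u=R+o(1)$, and $u(a+\cdot)\to U$ in $C^k_{loc}(\R^2)$ for every $k$.

\noindent (ii) Let $d=|(r,z)-a|$. Then $|1-\rho^2|+|\nabla u|\le1/100$ for $d\ge L_0-1$.

\noindent (iii) For $8L_0\le t\le R$,
\begin{gather}
\|\nabla\theta\|_{t\le d\le2t}+\|\nabla\theta\|_{d\ge R/8}\lesssim1,\label{shell}\\
\big\||\nabla\theta|^2+|\nabla^2\theta|+|\nabla\rho|+|\nabla^2\rho|\big\|_{d\ge t}\lesssim\frac1t,\qquad
\|1-\rho^2\|_{d\ge t}\lesssim\frac1t+\frac1{\sqrt R}.\label{tail}
\end{gather}
\end{proposition}

\begin{proof}
{\bf Step 1: the energy concentrates on one ring.} Let
\[ K=\{r\ge R^{1-\delta},\ \rho^2\le1-\delta\}.\]
Since $\nabla u$ is bounded, the integral of $(1-\rho^2)^2$ over a unit disc centered in $K$ is at least a constant depending on $\delta$. By \eqref{basic}, $K$ is covered by $C_\delta R^\delta\log R$ unit discs. Merge them into disjoint discs and let these grow by the factor $\lambda=R^{1-4\delta}$. For large $R$ the sum of the final radii is at most $R^{1-2\delta}$.

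Let $B_1,B_2,\dots$ be the final discs contained in $\{r\ge R^{1-\delta}\}$. Denote by $n_l$ the degree of $u$ on $\partial B_l$, and by $r_l$ the first coordinate of the center of $B_l$. On $B_l$ we have $r=(1+o(1))r_l$, and $|\nabla u|^2\ge(1-\delta)|\nabla(u/\rho)|^2$ outside the initial discs. Hence
\begin{equation}\label{disc}
\int_{B_l}e(u)\,dm\ge(1-6\delta)\,\pi|n_l|\,\frac{r_l}R\log R .
\end{equation}
In particular $\sum|n_l|r_l\le(1+C\delta)R$, with $C$ independent of $\delta$.

Outside the discs $B_l$, $\omega$ is supported in $\{r\le2R^{1-\delta}\}$. Also $\int_Hr|\omega|\lesssim R\log R$. Thus \eqref{mom} gives $\sum n_lr_l^2=(1+o(1))R^2$. Consequently one of the discs, say $B_1$, has $n_1\ne0$ and $|r_1-R|\le C\delta R$. By \eqref{basic} and \eqref{disc},
\begin{equation}\label{rest}
\int_{H\setminus B_1}e(u)\,dm\le C\delta\log R .
\end{equation}

A solution of \eqref{TW} with $c=0$ and modulus one is constant. By compactness there is thus $\tau\in(0,1/10)$ with the following property: if $c\le\tau$ and $\rho\ge1-\tau$ on a unit ball, then $|1-\rho^2|+|\nabla u|\le1/100$ at its center. We now fix $\delta$ so small that $|r_1-R|\le R/100$, and that \eqref{rest} allows us to apply the clearing-out theorem with this $\tau$. We obtain
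\begin{equation}\label{clear}
\rho\ge1-\tau\ \mbox{ at distance at least $R/10$ from the center of }B_1 .
\end{equation}

\medskip\noindent
{\bf Step 2: there is a single vortex.} In this step integrals are taken with respect to $dr\,dz$. By \eqref{basic},
\begin{equation}\label{flat}
\int_{r\ge2R/3}e(u)\le\frac85\pi\log R .
\end{equation}
In this region $u$ solves \eqref{GL} with a right-hand side bounded by $CR^{-1}\log R\,|\nabla u|$. Let $x\in H$ have first coordinate at least $3R/4$. Multiply the equation by $((r,z)-x)\cdot\nabla u$ and integrate over $B(x,t)$. This gives
\begin{equation}\label{locpoho}
\frac12\int_{B(x,t)}(1-\rho^2)^2\le t\int_{\partial B(x,t)}e(u)+o(1),\qquad t\le R^{9/10}.
\end{equation}
Averaging over $R^{1/5}\le t\le R^{9/10}$ with respect to $dt/t$, we get
\begin{equation}\label{pot}
\int_{B(x,R^{1/5})}(1-\rho^2)^2\le5\pi .
\end{equation}
Hence every limit of the functions $u(x+\cdot)$ is a constant of modulus one or a vortex of degree $\pm1$.

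Call $x$ \emph{bad} if $\rho^2(x)\le1/2$. Bad points exist because $n_1\ne0$, and they lie in $\{r\ge3R/4\}$ by \eqref{clear}. The limit at a bad point is a vortex. So there is a fixed $L$ such that $\frac12\int_{B(x,L)}(1-\rho^2)^2\ge0.95\pi$ for all bad $x$, once $R$ is large.

Suppose that two bad points $x,x'$ are at distance $D\to\infty$. We divide \eqref{locpoho} by $t$ and integrate over three disjoint regions. The first two are the annuli $L\le t\le\frac12\min(D,R^{9/10})$ about $x$ and about $x'$. The third is the annulus $2D\le t\le R^{9/10}$ about $x$, if it is not empty; there the left side of \eqref{locpoho} is at least $1.9\pi$. The total energy found is at least $(1.9\pi-o(1))(0.9\log R-C)$, which contradicts \eqref{flat}.

The bad set therefore has bounded diameter. The zero of $U$ is nondegenerate, so $u$ has exactly one zero $a=(R_u,z_u)$, and $a\in B_1$. Formula \eqref{mom} gives $\pi^2R^2=\pm\pi^2R_u^2+O(R\log R)$, the sign being the degree of the vortex. Thus the degree is $+1$ and $R_u/R\to1$. Under \eqref{norm} we have $u(a+\cdot)\to U$.

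Along any sequence of points with $d\to\infty$ and $d\le R/5$, the limit has no zeros and is therefore a constant of modulus one. For $d\ge R/5$ we use \eqref{clear}. This proves (ii).

\medskip\noindent
{\bf Step 3: the phase.} Let $k=k_0+\nabla\Phi$ be the Helmholtz decomposition of $k$ in $L^2(\R^3)$. The curl of $k$ is bounded and supported in $\{d\le L_0\}$. The Biot-Savart formula gives
\[ |k_0|\lesssim\frac1{1+d}\min\Big\{1,\frac Rd\Big\}.\]
The field $j+\frac c2(\rho^2-1)\vec e_3$ belongs to $L^2$ and is divergence free. Also $k-j=(1-\rho^2)k$ for $d\ge L_0$. Hence
\[ \|\nabla\Phi\|_{\R^3}\le\Big\|k-j+\frac c2(1-\rho^2)\vec e_3\Big\|_{\R^3}\le C+C\Big\|\frac{1-\rho^2}{1+d}\Big\|_{\R^3}+\frac1{100}\|\nabla\Phi\|_{\R^3}.\]
The middle term is bounded: use \eqref{pot} for $d\le R^{1/5}$ and \eqref{basic} elsewhere. So $\|\nabla\Phi\|_{\R^3}\lesssim1$. This proves \eqref{shell}, in fact for $L_0\le t\le R$.

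\medskip\noindent
{\bf Step 4: the tails.} Apply Lemma \ref{outer} to $(\partial_l\log\rho,\partial_l\theta)$, $l=1,2,3$. The choice $t=L_0$ gives $\|\nabla\rho\|_{d\ge2L_0}\lesssim1$. Using this and \eqref{shell} for larger $t$, we obtain the bounds on $\nabla^2\theta$, $\nabla\rho$ and $\nabla^2\rho$ in \eqref{tail}.

On an annulus $A=\{t\le d\le2t\}\subset H$ with $t\le R/4$, the measures $dm$ and $dr\,dz$ are comparable. Ladyzhenskaya's inequality gives
\[ \int_A|\nabla\theta|^4dm\lesssim\|\nabla\theta\|_A^2\big(\|\nabla^2\theta\|_A^2+t^{-2}\|\nabla\theta\|_A^2\big)\lesssim t^{-2}.\]
For $d\ge R/4$ we use $\|w\|^4_{L^4}\lesssim\|w\|_{L^2}\|\nabla w\|_{L^2}^3$ in $\R^3$, with $w$ equal to $|\nabla\theta|$ cut off between $d=R/8$ and $d=R/4$. Here $\|w\|_{L^2}^2\lesssim R$ and $\|\nabla w\|_{L^2}^2\lesssim R^{-1}$, so $\int w^4dm\lesssim R^{-2}$. Summing over dyadic annuli gives the bound on $|\nabla\theta|^2$. The bound on $1-\rho^2$ then follows from \eqref{mad}, because $c\|\nabla\theta\|_{d\ge L_0}\lesssim R^{-1/2}$.

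\medskip\noindent
{\bf Step 5: the radius.} Put $y=(r,z)-a$. The vorticity $\omega_U$ of $U$ is radial, so $\int y_1\omega=o(1)$ and $\int r^2\omega=2\pi R_u^2+o(R)$. For fixed $L$, the integral of $(k-j)_z$ over $\{d\le L\}$ tends to $0$, since the limiting integrand is odd in $y_1$. By \eqref{shell} and \eqref{tail}, applied on the dyadic annuli between $L$ and $R$ and on $\{d\geq R\}$,
\[ \int_{d\ge L}|1-\rho^2||\nabla\theta|\,dm\lesssim\frac1L+\frac{\log R}{\sqrt R}.\]
Since $L$ is arbitrary, \eqref{mom} gives $R^2=R_u^2+o(R)$. This completes the proof.
\end{proof}

\section{Proof of Theorem \ref{t1}}

\subsection{The main estimate}
Let $u_1\in\mathcal S_{p_1}$ and $u_2\in\mathcal S_{p_2}$ be normalized by \eqref{norm}, with speeds $c_1,c_2$ and zeros $a_1,a_2$. Assume that $|[p]|\le1$. We take $R$, $d$ and $dm$ to be those of $u_1$. By Proposition \ref{profile}, $a_2-a_1\to0$, and $u_2-u_1\to0$ at bounded distance from $a_1$.

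Both functions have degree one around the tube $\{d\le L_0\}$. Hence $u_2=u_1e^{\sigma+i\psi}$ in $\{d\ge L_0\}$ with a single-valued $\psi$. We choose the branch which is small on $\{L_0\le d\le4L_0\}$; there $|\sigma|+|\psi|\lesssim|[u]|$. Set
\[ N=\|[u]\|_{d\le4L_0}+|[c]|\log R .\]
By \eqref{basic}, the terms $h$ and $F$ in \eqref{coef} have norm at most $C|[c]|\sqrt{\log R}$. Lemma \ref{outer} therefore gives
\begin{equation}\label{out}
\big\||\sigma|+|\nabla\sigma|+|\nabla\psi|\big\|_{d\ge2L_0}\lesssim N .
\end{equation}

\begin{proposition}\label{lip}
If $p_1$ is large, then $N\lesssim|[p]|/R$.
\end{proposition}

Suppose that this fails. Then there is a sequence with $p_1\to\infty$, $N>0$ and
\begin{equation}\label{contra}
[p]=o(RN).
\end{equation}
We reach a contradiction in three steps.

Let $\phi(y)=N^{-1}[u](a_1+y)$. By \eqref{out} and Poincar\'e's inequality, $\phi$ is bounded in $L^2_{loc}(\R^2)$. It solves the linear equation obtained by subtracting the two equations \eqref{TW}, and the source term of this equation is $O([c]/N)=o(1)$. Hence $\phi\to\phi_\infty$ in $C^2_{loc}$, and $\LL_U\phi_\infty=0$. By \eqref{out}, $\phi_\infty\in\mathcal H$. Lemma \ref{planar} gives
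\begin{equation}\label{limit}
\phi_\infty=\lambda_0\,iU+\lambda_1\partial_1U+\lambda_2\partial_2U .
\end{equation}

\subsection{Step 1: the difference of the speeds is negligible}
In $\{d\ge2L_0\}$ we have $|\partial_zu|^2=\rho_z^2+\rho^2\theta_z^2$, and therefore
\[ \big|[\,|\partial_zu|^2]\big|+\big|[(1-\rho^2)^2]\big|\lesssim\big(e(u_1)+e(u_2)\big)^{1/2}\big(|\sigma|+|\nabla\sigma|+|\nabla\psi|\big).\]
In $\{d\le2L_0\}$ the left side is $O(N)$. The first identity in \eqref{poho}, together with \eqref{basic} and \eqref{out}, yields $|[cp]|\lesssim RN\sqrt{\log R}$. Since $[cp]=[c]\,p_2+c_1[p]$, we get from \eqref{contra} that
\begin{equation}\label{speed}
|[c]|\log R=o(N).
\end{equation}
By the definition of $N$, it follows that $\phi_\infty\ne0$.

\subsection{Step 2: $\lambda_0=\lambda_2=0$}
Let $s=R_{u_2}-R_{u_1}$. Since $u_2(a_2)=u_1(a_1)=0$,
\[ 0=N\phi(s,0)+\big(f'(0)+o(1)\big)s .\]
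Thus $s=O(N)$ and $\phi_\infty(0)$ is real. As $\phi_\infty(0)=f'(0)(\lambda_1+i\lambda_2)$, we get $\lambda_2=0$. Next, $\partial_ru_2(a_2)$ and $\partial_ru_1(a_1)$ are real, and $\nabla^2U(0)=0$. Hence
\[ 0=N\Imm\partial_1\phi(s,0)+o(s).\]
Since $\partial_1\phi_\infty(0)=i\lambda_0f'(0)$, we get $\lambda_0=0$.

\subsection{Step 3: $\lambda_1=0$}
We compute $[p]$ from \eqref{mom}. The function $[\omega]$ is supported in $\{d\le L_0\}$ and has integral zero, and $[\omega]/N\to\lambda_1\partial_1\omega_U$ uniformly. Therefore
\begin{equation}\label{m1}
\frac1{RN}\,\frac\pi2\int_Hr^2[\omega]\,dr\,dz\longrightarrow\pi\lambda_1\int y_1\,\partial_1\omega_U\,dy=-2\pi^2\lambda_1 .
\end{equation}

Fix $L\ge16L_0$. Let $\chi_L$ be a cut-off vanishing for $d\le L$ and equal to $1$ for $d\ge2L$, with $|\nabla\chi_L|\lesssim1/L$. For $U$ one has $k-j=O(|y|^{-3})$. Integrating by parts in the limit, we obtain
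\begin{equation}\label{m2}
\lim\frac1N\int(1-\chi_L)[(k-j)_z]\,dm=\lambda_1\int(1-\chi_L)\,\partial_1(k_U-j_U)_2\,dy=O(L^{-2}).
\end{equation}

On the support of $\chi_L$, in the notation of \eqref{coef},
\[ [(k-j)_z]=[(1-\rho^2)\theta_z]=(1-\alpha')\psi_z-\beta\sigma\hat\theta_z .\]
By \eqref{tail} and \eqref{out}, the first term contributes at most $CN(L^{-1}+o(1))$. The Cauchy-Schwarz inequality is not sufficient for the second, because $\|\theta_z\|_{d\ge L}^2$ is of order $\log R$. We use instead the first equation in \eqref{sys}, tested with $\chi_L\hat\theta_z/\alpha$:
\[ \int\chi_L\beta\sigma\hat\theta_z\,dm=-\int\Big(\alpha\nabla\sigma\cdot\nabla\frac{\chi_L\hat\theta_z}\alpha+2\chi_L\hat\theta_z\,\hat v\cdot\nabla\psi+[c]\,\chi_L\hat\theta_z^2\Big)dm .\]
By \eqref{shell}, \eqref{tail} and \eqref{basic},
\[ \|\nabla(\chi_L\hat\theta_z/\alpha)\|_{\R^3}+\|\chi_L\hat\theta_z\hat v\|_{\R^3}\lesssim L^{-1}+o(1).\]
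The last term of the integral is $O(|[c]|\log R)$, which is $o(N)$ by \eqref{speed}. With \eqref{out} this gives
\begin{equation}\label{m3}
\Big|\int\chi_L[(k-j)_z]\,dm\Big|\lesssim N\big(L^{-1}+o(1)\big).
\end{equation}

Combining \eqref{mom}, \eqref{contra} and \eqref{m1}--\eqref{m3}, we find $|\lambda_1|\lesssim1/L$ for all large $L$. So $\lambda_1=0$ and $\phi_\infty=0$, in contradiction with Step 1. Proposition \ref{lip} is proved.

\subsection{Conclusion}
If $p_1=p_2$, then $N=0$. So $c_1=c_2$, and $u_1=u_2$ on an open set, hence everywhere by analyticity. This is part (i). By Theorem \ref{t0} and \eqref{upper}, every minimizer belongs to $\mathcal S_p$ after a translation, and part (ii) follows.

The assertion on the zero set is contained in Proposition \ref{profile}. By \eqref{tail}, $V=O(R)$ and $\int_{d\ge8L_0}|1-\rho^2||\nabla\theta|^2dm\lesssim1$. On the circle $\{d=t\}\subset H$ the phase has degree one and $r\ge R_u-t$. Hence
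\[ \int e(u)\,dm\ge\int_{8L_0}^{R/2}\frac{R_u-t}R\,\frac\pi t\,dt-C\ge\pi\log R-C .\]
Together with \eqref{upper} this gives the expansion of $E_{\min}$. The expansion of $c(p)$ follows from \eqref{poho}. \qed

\medskip
From now on $u_p$ is normalized by \eqref{norm}. The function $\bar u_p(r,-z)$ belongs to $\mathcal S_p$ and also satisfies \eqref{norm}. Therefore
\begin{equation}\label{sym}
u_p(r,-z)=\bar u_p(r,z).
\end{equation}
In particular $u_p(r,0)>0$ for $r>R_{u_p}$, and $u_p\to1$ at infinity. This is the normalization used in the introduction.

\section{Proof of Theorem \ref{t3}}

Here we use Theorem \ref{t2}. Its proof, given in Section \ref{sec6}, does not depend on this section.

\medskip\noindent
{\bf Proof of (i).} Fix $p>p_0$ and write $u=u_p$. Apply Proposition \ref{lip} to $u_1=u$ and $u_2=u_{p+s}$. By \eqref{sym}, the phase difference $\psi$ vanishes on the half-line $\{z=0,\ r\ge R_u+L_0\}$, so it tends to $0$ at infinity. By \eqref{out}, Sobolev's inequality and elliptic estimates, the quotients $([u]/s,[c]/s)$ are precompact in $C^k_{loc}\times\R$ as $s\to0$. Any limit $(\phi,\gamma)$ is axisymmetric and satisfies
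\begin{equation}\label{lin}
\phi\in X,\qquad \phi(r,-z)=\bar\phi(r,z),\qquad \LL\phi=i\gamma\,\partial_zu,\qquad \ell(\phi)=1 .
\end{equation}
Here $\ell$ is the linearization at $u$ of the right side of \eqref{mom}. To pass to the limit in the last condition, note that in $\{d\ge2L_0\}$ the integrand is $s^{-1}((1-\alpha')\psi_z-\beta\sigma\hat\theta_z)$. The functions $\psi_z/s$ and $\sigma/s$ converge weakly in $L^2$, and their coefficients converge strongly by \eqref{out}.

By Theorem \ref{t2}, an axisymmetric element of the kernel is a multiple of $\partial_zu$. This function changes sign under the symmetry in \eqref{lin}. So the kernel contains no nonzero axisymmetric function with that symmetry, and it follows that $\gamma\ne0$. If $(\tilde\phi,\tilde\gamma)$ is a second axisymmetric solution of \eqref{lin}, then $\tilde\gamma\phi-\gamma\tilde\phi=0$ for the same reason. Applying $\ell$ gives $\tilde\gamma=\gamma$, and then $\tilde\phi=\phi$.

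Thus the difference quotients converge, and $c'(p)\ne0$. The derivatives obey the same bounds as the quotients, locally uniformly in $p$. The same compactness and uniqueness argument shows that they are continuous. Since $c>0$ and $c\to0$ as $p\to\infty$, we have $c'<0$. Finally $E_{\min}'=c$, by Theorem \ref{t0} and the continuity of $c$.

\medskip\noindent
{\bf Proof of (ii).} Let $c=c(p)$, and let $w$ be any traveling wave of speed $c$. Put $w_\lambda(x)=w(x_1/\lambda,x_2/\lambda,z)$. Then $P(w_\lambda)=\lambda^2P(w)$, and by \eqref{poho}
\[ (E-cP)(w_\lambda)=\frac12\int\big(|\partial_{x_1}w|^2+|\partial_{x_2}w|^2\big)=(E-cP)(w).\]
Since $P(w)>0$, we can choose $\lambda$ with $P(w_\lambda)=p$. This gives
\[ (E-cP)(w)\ge E_{\min}(p)-cp=(E-cP)(u_p).\]
If equality holds, then $w_\lambda=u_p$ up to a translation and a phase. Both $w$ and $w_\lambda$ then solve \eqref{TW} with speed $c$, so $(\lambda^2-1)(\partial_{x_1}^2+\partial_{x_2}^2)u_p=0$. By \eqref{decay} this forces $\lambda=1$.

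\medskip\noindent
{\bf Proof of (iii).} The set of minimizers is orbitally stable by Theorem \ref{t0}, and it is a single orbit by Theorem \ref{t1}. \qed

\section{Proof of Theorem \ref{t2}}\label{sec6}

Let $u=u_p$. We use the form $Q^\sharp$ of \eqref{split}, with a fixed cut-off $\chi(d)$ passing from $0$ to $1$ between $d=L_0$ and $d=2L_0$. By \eqref{decay}, $Q^\sharp$ is continuous on $X$, and so it equals $Q$ there. It is also defined on $X+\R\,iu$, and
\begin{equation}\label{gauge}
Q^\sharp(\phi+\gamma\,iu)=Q(\phi)\qquad\mbox{for }\phi\in X,\ \gamma\in\R .
\end{equation}
Indeed, the mixed term vanishes for $\phi\in C_c^\infty$ because $\LL(iu)=0$, and then for all $\phi\in X$ by density. Moreover $Q^\sharp(iu)=\frac12\int((1-\chi)\Delta\rho^2-\nabla\chi\cdot\nabla\rho^2)=0$.

Let $Z_0=iU$, $Z_1=\partial_1U$ and $Z_2=\partial_2U$. For axisymmetric $\phi$ put
\[ \ell_l(\phi)=\int_{|y|<1}\la\phi(a+y),Z_l(y)\ra\,dy,\qquad l=0,1,2 .\]

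\begin{lemma}\label{pos}
Let $p$ be large. If $\phi\in X+\R\,iu$ is axisymmetric and nonzero, and $\ell_0(\phi)=\ell_1(\phi)=\ell_2(\phi)=0$, then $Q^\sharp(\phi)>0$.
\end{lemma}

\begin{proof}
Suppose that $Q^\sharp(\phi)\le0$ along a sequence $p\to\infty$. By Proposition \ref{profile}(ii),
\[ q_1\ge\tfrac12(|\nabla\sigma|^2+\sigma^2+|\nabla\psi|^2)\qquad\mbox{for }d\ge L_0 .\]
Also $q_0\ge\frac12|\nabla\phi|^2-C|\phi|^2$, and $|Y|\lesssim|\phi|^2$ on the support of $\nabla\chi$. Hence
\[ \|\nabla\phi\|_{d\le2L_0}+\big\||\sigma|+|\nabla\sigma|+|\nabla\psi|\big\|_{d\ge2L_0}\lesssim\|\phi\|_{d\le2L_0}.\]
The right side cannot vanish, and we normalize it to be $1$. Then $\phi(a+\cdot)$ converges weakly in $H^1_{loc}$ to some $\phi_\infty\in\mathcal H$, which is nonzero by Rellich's theorem.

Divide \eqref{split} by $2\pi R$. The coefficients converge locally uniformly to those of $Q_U^\sharp$, and $q_1\geq0$ wherever $\chi\neq0$. Lower semicontinuity gives $Q_U^\sharp(\phi_\infty)\le0$. By Lemma \ref{planar}, $\phi_\infty$ is a combination of $Z_0,Z_1,Z_2$. The three orthogonality conditions pass to the limit and give $\phi_\infty=0$, a contradiction.
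\end{proof}

Let $\vartheta$ be the azimuthal angle. For $\phi\in X$ write
\[ \phi=\phi_0+\sum_{n\ge1}(\phi_n\cos n\vartheta+\tilde\phi_n\sin n\vartheta).\]
The coefficients are axisymmetric elements of $X$, with $\phi_n/r,\tilde\phi_n/r\in L^2$ for $n\ge1$. Since $u$ does not depend on $\vartheta$,
\[ Q(\phi)=Q(\phi_0)+\frac12\sum_{n\ge1}\big(Q_n(\phi_n)+Q_n(\tilde\phi_n)\big),\qquad Q_n(w)=Q(w)+n^2\int\frac{|w|^2}{r^2}.\]
If $\LL\phi=0$, each term of the series is also in the kernel. The function $\partial_{x_1}u=\partial_ru\cos\vartheta$ belongs to the kernel. Hence $\partial_ru\in X$ lies in the kernel of $Q_1$, and in particular
\begin{equation}\label{neg}
Q(\partial_ru)=-\int\frac{|\partial_ru|^2}{r^2}<0 .
\end{equation}

The matrix of the functionals $\ell_l$ on $(iu,\partial_ru,\partial_zu)$ converges to the Gram matrix of $Z_0,Z_1,Z_2$ on the unit disc, which is invertible. Thus every axisymmetric $w\in X$ can be written uniquely as
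\[ w=\mu_0\,iu+\mu_1\partial_ru+\mu_2\partial_zu+w^\perp,\qquad \ell_l(w^\perp)=0\quad(l=0,1,2).\]
By \eqref{gauge}, the equation $\LL\partial_zu=0$ and Lemma \ref{pos},
\begin{equation}\label{key}
Q(w-\mu_1\partial_ru)=Q^\sharp(w^\perp)\ge0,
\end{equation}
with equality only if $w^\perp=0$. In that case $\mu_0=0$ as well, because $iu\notin X$. We now examine the modes in turn.

\medskip\noindent
{\bf Mode $n=0$.} By \eqref{neg} and \eqref{key}, $Q$ has index one on axisymmetric functions. If $\LL w=0$, then $Q(w-\mu_1\partial_ru)=\mu_1^2Q(\partial_ru)$. The left side is nonnegative by \eqref{key}, so \eqref{neg} gives $\mu_1=0$. Equality then holds in \eqref{key}, and $w=\mu_2\partial_zu$.

\medskip\noindent
{\bf Mode $n=1$.} Since $\partial_ru$ lies in the kernel of $Q_1$, \eqref{key} gives
\[ Q_1(w)=Q_1(w-\mu_1\partial_ru)\ge\int\frac{|w-\mu_1\partial_ru|^2}{r^2}.\]
So $Q_1\ge0$, and it vanishes only on multiples of $\partial_ru$. These produce $\partial_{x_1}u$ and $\partial_{x_2}u$.

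\medskip\noindent
{\bf Modes $n\ge2$.} Here $Q_n(w)\ge(n^2-1)\int|w|^2/r^2$, which is positive for $w\ne0$.

\medskip
Hence $Q$ has index one, and the kernel is spanned by the three translations. \qed

\begin{thebibliography}{99}

\bibitem{AHLW} W. Ao, Y. Huang, Y. Liu and J. Wei, Generalized Adler-Moser polynomials and multiple vortex rings for the Gross-Pitaevskii equation, {\em SIAM J. Math. Anal.} 53 (2021).

\bibitem{BR} J. Bellazzini and D. Ruiz, Finite energy traveling waves for the Gross-Pitaevskii equation in the subsonic regime, {\em Amer. J. Math.} 145 (2023).

\bibitem{BGS} F. Bethuel, P. Gravejat and J.-C. Saut, Travelling waves for the Gross-Pitaevskii equation II, {\em Comm. Math. Phys.} 285 (2009), 567-651.

\bibitem{BOS} F. Bethuel, G. Orlandi and D. Smets, Vortex rings for the Gross-Pitaevskii equation, {\em J. Eur. Math. Soc.} 6 (2004), 17-94.

\bibitem{BMR} H. Brezis, F. Merle and T. Rivi\`ere, Quantization effects for $-\Delta u=u(1-|u|^2)$ in $\R^2$, {\em Arch. Rational Mech. Anal.} 126 (1994), 35-58.

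\bibitem{CQYZZ} D. Cao, G. Qin, W. Yu, W. Zhan and C. Zou, Existence, uniqueness and stability of steady vortex rings of small cross-section, arXiv preprint, 2022.

\bibitem{Ch} D. Chiron, Travelling waves for the Gross-Pitaevskii equation in dimension larger than two, {\em Nonlinear Anal.} 58 (2004), 175-204.

\bibitem{CM2} D. Chiron and M. Mari\c s, Rarefaction pulses for the nonlinear Schr\"odinger equation in the transonic limit, {\em Comm. Math. Phys.} 326 (2014), 329-392.

\bibitem{CM} D. Chiron and M. Mari\c s, Traveling waves for nonlinear Schr\"odinger equations with nonzero conditions at infinity, {\em Arch. Ration. Mech. Anal.} 226 (2017), 143-242.

\bibitem{CP1} D. Chiron and E. Pacherie, Smooth branch of travelling waves for the Gross-Pitaevskii equation in $\R^2$ for small speed, {\em Ann. Sc. Norm. Super. Pisa Cl. Sci.} 22 (2021).

\bibitem{CP2} D. Chiron and E. Pacherie, Coercivity for travelling waves in the Gross-Pitaevskii equation in $\R^2$ for small speed, {\em Publ. Mat.} 67 (2023).

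\bibitem{CP3} D. Chiron and E. Pacherie, A uniqueness result for the two-vortex traveling wave in the nonlinear Schr\"odinger equation, {\em Anal. PDE} 16 (2023).

\bibitem{DFK} M. del Pino, P. Felmer and M. Kowalczyk, Minimality and nondegeneracy of degree-one Ginzburg-Landau vortex as a Hardy's type inequality, {\em Int. Math. Res. Not.} (2004), no. 30, 1511-1527.

\bibitem{Fa} A. Farina, From Ginzburg-Landau to Gross-Pitaevskii, {\em Monatsh. Math.} 139 (2003), 265-269.

\bibitem{Gr1} P. Gravejat, A non-existence result for supersonic travelling waves in the Gross-Pitaevskii equation, {\em Comm. Math. Phys.} 243 (2003), 93-103.

\bibitem{Gr2} P. Gravejat, Decay for travelling waves in the Gross-Pitaevskii equation, {\em Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire} 21 (2004), 591-637.

\bibitem{GLQW} C. Gui, S. Lai, G. Qin and J. Wei, Planar Gross-Pitaevskii traveling waves at every subsonic speed, arXiv:2609.08906.

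\bibitem{Je} R. L. Jerrard, Lower bounds for generalized Ginzburg-Landau functionals, {\em SIAM J. Math. Anal.} 30 (1999), 721-746.

\bibitem{JPR} C. A. Jones, S. J. Putterman and P. H. Roberts, Motions in a Bose condensate V, {\em J. Phys. A} 19 (1986), 2991-3011.

\bibitem{JR} C. A. Jones and P. H. Roberts, Motions in a Bose condensate IV, {\em J. Phys. A} 15 (1982), 2599-2619.

\bibitem{LW} F.-H. Lin and J. Wei, Superfluids passing an obstacle and vortex nucleation, arXiv preprint, April 2018.

\bibitem{Ma} M. Mari\c s, Traveling waves for nonlinear Schr\"odinger equations with nonzero conditions at infinity, {\em Ann. of Math.} 178 (2013), 107-182.

\bibitem{Mi} P. Mironescu, Les minimiseurs locaux pour l'\'equation de Ginzburg-Landau sont \`a sym\'etrie radiale, {\em C. R. Acad. Sci. Paris S\'er. I Math.} 323 (1996), 593-598.

\bibitem{Sa} E. Sandier, Lower bounds for the energy of unit vector fields and applications, {\em J. Funct. Anal.} 152 (1998), 379-403.

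\bibitem{SS} E. Sandier and S. Serfaty, {\em Vortices in the Magnetic Ginzburg-Landau Model}, Birkh\"auser, Boston, 2007.

\end{thebibliography}
\end{document}
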